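\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbf S}
\newcommand{\bV}{\mathbf V}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle_j}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}

\title[Global second-order regularity for nonlinear Stokes systems]{A four-point inequality and global second-order regularity for nonlinear Stokes systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

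\begin{document}

\begin{abstract}
Solutions to the generalized Stokes system with no-slip boundary condition are shown to have the natural second-order regularity $\sqrt{a(|Du|)}\,Du\in W^{1,2}(\Omega)$. The result holds in every dimension, for viscosities $a$ that need not be powers. In particular, it covers the $p$-Stokes system for every $1<p<\infty$. The boundary only has to satisfy the multiplier condition of the linear theory, for which $C^{1,\alpha}$ with $\alpha>\frac12$ suffices. In the plane, H\"older continuity of $Du$ up to the boundary follows for every $p>1$.
\end{abstract}

\maketitle

\section{Introduction}

A solution to the linear Stokes system that vanishes on the boundary of a smooth bounded domain obeys the estimate $\|\nabla^2u\|_{L^2}\le C\|f\|_{L^2}$. The usual proof has three steps. One bounds the tangential derivatives of $\nabla u$, then the tangential derivatives of the pressure, and finally reads off the remaining derivatives from the system.

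Steady flows of fluids with shear-dependent viscosity are described by the problem
\begin{equation}\label{stokes}
\begin{cases}
-\dv\big(a(|Du|)Du\big)+\nabla\pi=f &\text{in }\Omega,\\
\dv u=0&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega .
\end{cases}
\end{equation}
Here $\Omega$ is a bounded domain in $\R^n$, $n\ge2$, and $Du$ is the symmetric part of $\nabla u$. The choice $a(t)=(\kappa+t)^{p-2}$, with $\kappa\ge0$ and $p>1$, gives the $p$-Stokes system. The counterpart of the linear estimate is the so-called natural regularity
\begin{equation}\label{natural}
\sqrt{a(|Du|)}\,Du\in W^{1,2}(\Omega).
\end{equation}
It is also the hypothesis on the velocity under which optimal convergence rates for finite element methods are proved \cite{BBDR}.

Property \eqref{natural} is known for periodic problems \cite{MNRR}, in the interior \cite{DK}, and under perfect slip conditions \cite{KT}. Under the no-slip condition, the second of the three steps breaks down. It calls for a bound on the pressure gradient with the weight $1/a(|Du|)$, and this weight is not under control. The problem has been studied in \cite{MNR,BdV,BKR} for $p>2$ and in \cite{BR17} for $p<2$, among many other papers. In three dimensions these works lose part of the regularity in the normal direction. In the plane, the H\"older continuity of the gradient up to the boundary was obtained in \cite{KMS} for $\kappa>0$ and $p>\frac32$. To our knowledge, \eqref{natural} has remained open for $n\ge3$ and $p\ne2$, even in smooth domains.

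More is known when there is no pressure. For systems depending on the symmetric gradient, \eqref{natural} holds in $C^{2,1}$ domains \cite{BR22,BD}; see \cite{GP} for recent interior results. For equations and systems depending on the full gradient, Cianchi and Maz'ya \cite{CM18,CM19} and Balci, Cianchi, Diening and Maz'ya \cite{BCDM} derived global $W^{1,2}$-bounds for $a(|\nabla u|)\nabla u$ from a pointwise differential inequality. Their assumptions on $\partial\Omega$ are minimal, and for the $p$-Laplace system \cite{BCDM} requires $p>2(2-\sqrt2)$. A local $L^q$ theory for equations is developed in \cite{DKM}. That approach works up to the boundary because the boundary integral it produces only involves curvatures. For \eqref{stokes} one gets in addition $\int_{\partial\Omega}\nabla\pi\cdot\partial_\nu u$, a term of top order with no sign.

In this paper we prove \eqref{natural} for problem \eqref{stokes}. There is no restriction on $n$ or $p$, the function $a$ need not be a power, and $\partial\Omega$ is only subject to the condition that appears in the $W^{2,2}$ theory of the Laplacian.

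The proof never estimates the pressure, and does not solve the system for normal derivatives. We differentiate the system in an arbitrary fixed direction $x_k$, and test it with $\partial_ku-W$, where $W$ is a Whitney extension of the trace of $\partial_ku$. Since $W$ is smooth at the scale of the distance from $\partial\Omega$, its contribution is a sum of products of an interior increment of the stress and a boundary increment of $\nabla u$. An elementary inequality involving four matrices bounds these products. The outcome is that \emph{all} the derivatives of the field in \eqref{natural} are controlled by the $H^{1/2}$ seminorm of its trace. That seminorm is at most the geometric mean of the norms of the tangential and of the normal derivatives, and this closes the estimate.

We do not decide whether the bound $p>2(2-\sqrt2)$ can be removed from the stress estimate of \cite{BCDM}. For the Stokes system, a stress estimate valid for all $p>1$ is impossible (Remark \ref{bending}). This is why \eqref{natural} is the appropriate statement here.

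\section{Main results}

Throughout, $a\in C^1(0,\infty)$ is a positive function such that
\begin{equation}\label{indices}
-1<i_a:=\inf_{t>0}\frac{ta'(t)}{a(t)},\qquad s_a:=\sup_{t>0}\frac{ta'(t)}{a(t)}<\infty .
\end{equation}
We fix numbers $i,s$ with $-1<i\le\min\{i_a,0\}$ and $\max\{s_a,0\}\le s<\infty$. A constant is called \emph{structural} if it depends only on $n,i,s$. Set $b(t)=a(t)t$ and $B(t)=\int_0^tb$, and let $\widetilde B$ be the Young conjugate of $B$. For $P\in\R^{n\times n}_{\rm sym}$ define
\[
\bS(P)=a(|P|)P,\qquad \bV(P)=\sqrt{a(|P|)}\,P,
\]
with $\bS(0)=\bV(0)=0$.

\begin{theorem}\label{four}{\rm\bf[Four-point inequality]}
Let $P,P',Q,Q'\in\R^{n\times n}_{\rm sym}$, and let $L,L':\R^{n\times n}_{\rm sym}\to\R^n$ be linear maps of norm at most $2$. Set
\begin{align*}
\Delta&=\operatorname{diam}\{\bV(P),\bV(P'),\bV(Q),\bV(Q')\},\\
Y&=|L'|\,|\bV(Q)-\bV(Q')|+|L-L'|\big(|\bV(Q)|+|\bV(Q')|\big).
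\end{align*}
For every $\ep>0$ there exists $C=C(n,i,s,\ep)$ such that
\begin{equation}\label{fourpoint}
|\bS(P)-\bS(P')|\,|LQ-L'Q'|\le\ep\Delta^2+CY^2 .
\end{equation}
\end{theorem}

We next describe the admissible domains. For $E\subset\R^{n-1}$, put
\[
[v]_E^2=\iint_{E\times E}\frac{|v(z)-v(\zeta)|^2}{|z-\zeta|^n}\,dz\,d\zeta,\qquad \|v\|_{H^{1/2}}^2=[v]^2_{\R^{n-1}}+\|v\|^2_{L^2(\R^{n-1})}.
\]
Given $\lambda\in(0,\frac18]$, let $\cM_\lambda$ be the class of Lipschitz functions $\gamma:\R^{n-1}\to\R$ such that $|\nabla\gamma|\le\lambda$ and
\begin{equation}\label{mult}
\iint\frac{|\nabla\gamma(z)-\nabla\gamma(\zeta)|^2}{|z-\zeta|^n}\,v(z)^2\,dz\,d\zeta\le\lambda^2\|v\|^2_{H^{1/2}}\qquad\text{for all }v\in H^{1/2}(\R^{n-1}).
\end{equation}
We write $\partial\Omega\in\cM_\lambda$ if, near each boundary point and after a rigid motion, $\Omega$ agrees with $\{x_n>\gamma(x')\}$ for some $\gamma\in\cM_\lambda$.

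The size of the datum is measured through the function
\[
\Phi(\tau)=\sup_{t>0}\Big(\frac{\tau^2}{a(t)}-a(t)t^2\Big)\in[0,\infty],\qquad\tau\ge0 .
\]
A weak solution to \eqref{stokes} is a divergence-free field $u\in W^{1,B}_0(\Omega)$ such that $\int_\Omega\bS(Du):D\psi=\int_\Omega f\cdot\psi$ for all divergence-free $\psi\in C_0^\infty(\Omega)$. For the data considered below it exists and is unique; see Section \ref{spaces}.

\begin{theorem}\label{main}{\rm\bf[Global estimates under minimal boundary regularity]}
Let $n\ge2$ and assume \eqref{indices}. There exists a structural constant $\lambda>0$ with the following property. Let $\Omega\subset\R^n$ be a bounded domain with $\partial\Omega\in\cM_\lambda$. Let $f=f_1+f_2$, where $\Phi(|f_1|)\in L^1(\Omega)$ and $f_2\in W^{1,\widetilde B}(\Omega)$. Then the weak solution $u$ to \eqref{stokes} satisfies $\bV(Du)\in W^{1,2}(\Omega)$, and
\begin{equation}\label{mainest}
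\int_\Omega B(|\nabla u|)+|\nabla\bV(Du)|^2\,dx\le C\int_\Omega\Phi(|f_1|)+\widetilde B(|f_2|)+\widetilde B(|\nabla f_2|)\,dx
\end{equation}
with $C=C(n,i,s,\Omega)$.
\end{theorem}

\begin{remark}\label{holderdomain}
Up to constants, $\gamma\in\cM_\lambda$ means that $\nabla\gamma$ is a multiplier of $H^{1/2}$ of norm at most $\lambda$. This is the condition of Maz'ya and Shaposhnikova for linear problems; see \cite[Chapter 14]{MS}, where its sharpness is also discussed. If $\partial\Omega\in C^{1,\alpha}$ with $\alpha>\frac12$, then $\partial\Omega\in\cM_\lambda$ for every $\lambda$. Indeed, take coordinates with $\gamma(0)=0$ and $\nabla\gamma(0)=0$, and cut off $\gamma$ at scale $\rho$. Then $|\nabla\gamma(z)-\nabla\gamma(\zeta)|\le C\min\{|z-\zeta|,\rho\}^\alpha$, so the integral in $\zeta$ in \eqref{mult} is at most $C\rho^{2\alpha-1}$.
\end{remark}

\begin{corollary}\label{power}{\rm\bf[The $p$-Stokes system]}
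Let $a(t)=(\kappa+t)^{p-2}$ with $\kappa\ge0$ and $1<p<\infty$, and let $\Omega$ be as in Theorem \ref{main}. Then \eqref{natural} holds in each of the following cases:
\begin{itemize}
\item[(i)] $p\le2$ and $f\in L^{p'}(\Omega)$;
\item[(ii)] $p>2$, $\kappa>0$ and $f\in L^2(\Omega)$;
\item[(iii)] $p>2$ and $f\in W^{1,p'}(\Omega)$.
\end{itemize}
If $n=3$, then $\nabla u\in L^{3p}(\Omega)$. Moreover, $u\in W^{2,\frac{3p}{p+1}}(\Omega)$ in case {\rm(i)}, and $\bS(Du),\pi\in W^{1,\frac{3p}{2p-1}}(\Omega)$ in cases {\rm(ii)} and {\rm(iii)}.
\end{corollary}

The convective term can be added in the shear-thickening case, which includes Ladyzhenskaya's model.

\begin{corollary}\label{NS}{\rm\bf[Convective and unsteady flows]}
Let $n\le3$, let $a$ and $\Omega$ be as in Theorem \ref{main}, and assume that $\inf a>0$. Let $f\in L^2(\Omega)$, and let $u$ be any weak solution to \eqref{stokes} with $(u\cdot\nabla)u$ added on the left-hand side. Then
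\begin{equation}\label{NSest}
\|\bV(Du)\|^2_{W^{1,2}(\Omega)}\le C\big(\|f\|_{L^2(\Omega)}^2+\|\nabla u\|_{L^2(\Omega)}^6\big),\qquad C=C(n,i,s,\inf a,\Omega).
\end{equation}
Hence every weak solution to the unsteady problem with $u\in L^\infty(0,T;W^{1,B}_0(\Omega))$ and $f,\partial_tu\in L^2((0,T)\times\Omega)$ satisfies $\bV(Du)\in L^2(0,T;W^{1,2}(\Omega))$.
\end{corollary}

Thus spatial regularity up to the boundary is reduced to regularity in time. For the latter, when $n=3$ and $p\ge\frac{11}5$, see \cite{BKP}.

\begin{theorem}\label{plane}{\rm\bf[H\"older continuity in the plane]}
Let $\Omega\subset\R^2$ be a bounded domain with $\partial\Omega\in C^{1,\alpha}$, $\frac12<\alpha\le1$. Assume that $a$ is monotone and satisfies \eqref{indices}, and that $f\in W^{1,\infty}(\Omega)$. Then the weak solution to \eqref{stokes} satisfies $\bV(Du)\in W^{1,q}(\Omega)$ for some $q>2$, and $Du$ is H\"older continuous in $\overline\Omega$. This applies to the $p$-Stokes system for all $p>1$ and $\kappa\ge0$.
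\end{theorem}

\begin{remark}\label{bending}
Let $a(t)=t^{p-2}$ and $u=(x_1x_2,-\frac12(x_1^2+x_2^2),0,\dots,0)$. Then $Du=x_2\operatorname{diag}(1,-1,0,\dots,0)$, and $u$ solves the system in $\R^n$ with $f=0$ and $\pi=\bS(Du)_{22}$. The stress $\bS(Du)$ is not in $W^{1,2}_{\rm loc}$ if $p\le\frac32$. Also, for any given $q>2$, $\bV(Du)\notin W^{1,q}_{\rm loc}$ if $p$ is close to $1$. So the exponent $2$ in \eqref{natural} is the best one that is valid for all $p$.
\end{remark}

\section{The pointwise inequality}

In this section and the next, the constants in $\lesssim$ and $\approx$ are structural unless otherwise stated. By \eqref{indices},
\begin{equation}\label{growth}
K^{i}a(t)\le a(Kt)\le K^sa(t)\qquad\text{for }K\ge1,\ t>0 .
\end{equation}
Hence $b$ is increasing, and $B(t)\approx a(t)t^2\approx\widetilde B(b(t))$. In particular $|\bV(P)|^2\approx B(|P|)$. We shall use the standard equivalences \cite{DE}
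\begin{equation}\label{equiv}
\begin{gathered}
|\bS(P)-\bS(Q)|\approx a(|P|+|Q|)|P-Q|,\\
|\bV(P)-\bV(Q)|^2\approx(\bS(P)-\bS(Q)):(P-Q)\approx a(|P|+|Q|)|P-Q|^2 .
\end{gathered}
\end{equation}
They imply that
\begin{equation}\label{far}
|\bV(P)-\bV(Q)|\approx|\bV(P)|\qquad\text{if }|P|\ge2|Q| .
\end{equation}
Inequality \eqref{fourpoint} is a relative of the change of shift lemma of \cite{DKr}. We give a direct proof.

\begin{proof}[Proof of Theorem \ref{four}]
Set $m=|P|+|P'|$ and $\mu=|Q|+|Q'|$. We may assume that both are positive. Since $|LQ-L'Q'|\le|L'||Q-Q'|+|L-L'|\mu$, formulas \eqref{equiv} give
\begin{equation}\label{two}
|LQ-L'Q'|\lesssim\min\Big\{\frac{Y}{\sqrt{a(\mu)}},\,\mu\Big\},\qquad|\bS(P)-\bS(P')|\lesssim\min\big\{\sqrt{a(m)}\,\Delta,\ b(m)\big\}.
\end{equation}
Let $K\ge4$, and call $\Pi$ the left-hand side of \eqref{fourpoint}.

If $m>K\mu$, then $\Delta^2\gtrsim b(m)m$ by \eqref{far}. Therefore $\Pi\lesssim b(m)\mu\lesssim K^{-1}\Delta^2$.

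If $\mu>Km$, then likewise $\Delta^2\gtrsim b(\mu)\mu$. By \eqref{growth}, $\Pi\lesssim b(m)\mu\le K^{-1-i}b(\mu)\mu\lesssim K^{-1-i}\Delta^2$.

As $i>-1$, we can fix $K$ so large that $\Pi\le\ep\Delta^2$ in both cases. In the remaining case, $a(m)\le C_Ka(\mu)$. Hence $\Pi\le C_K\Delta Y$, and Young's inequality completes the proof.
\end{proof}

Two cruder inequalities will take care of lower-order terms.

\begin{lemma}\label{crude}
In the notation of Theorem \ref{four},
\begin{equation}\label{crude1}
|\bS(P)|\,|LQ-L'Q'|\lesssim\big(|\bV(P)|+|\bV(Q)|+|\bV(Q')|\big)(Y+\Delta).
\end{equation}
If $a$ is non-increasing, then also
\begin{equation}\label{crude2}
|\bS(P)-\bS(P')|\,|LQ-L'Q'|\lesssim\Delta\,Y .
\end{equation}
\end{lemma}

\begin{proof}
We use \eqref{two}. If $|P|\le4\mu$, the left-hand side of \eqref{crude1} is $\lesssim b(\mu)Y/\sqrt{a(\mu)}\approx(|\bV(Q)|+|\bV(Q')|)Y$. Otherwise it is $\lesssim b(|P|)|P|=|\bV(P)|^2\lesssim|\bV(P)|\Delta$.

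Let $a$ be non-increasing. If $\mu\le4m$, then $a(m)\lesssim a(\mu)$ and \eqref{crude2} follows. If $\mu>4m$, the left-hand side of \eqref{crude2} is $\lesssim b(\mu)Y/\sqrt{a(\mu)}=\sqrt{a(\mu)}\,\mu Y\lesssim\Delta Y$, by \eqref{far}.
\end{proof}

\section{Function spaces}\label{spaces}

\subsection{Korn inequalities}
Both $B$ and $\widetilde B$ satisfy the $\Delta_2$-condition, with structural constants. Hence, by \cite[Section 6]{DRS}, on a bounded Lipschitz domain $U$ one has
\begin{align}
\int_UB(|v|)+B(|\nabla v|)&\le C\int_UB(|Dv|)&&\text{for }v\in W_0^{1,B}(U),\label{korn1}\\
\int_UB(|\nabla v-(\nabla v)_U|)&\le C\int_UB(|Dv-(Dv)_U|)&&\text{for }v\in W^{1,B}(U).\label{korn2}
\end{align}
Here $(\cdot)_U$ is the mean over $U$, and $C$ depends only on $n,i,s$, the diameter of $U$ and its John constant. The Bogovski\u\i\ operator is bounded from $L^B$ into $W_0^{1,B}$, by the same reference. So smooth compactly supported divergence-free fields are dense among the divergence-free fields in $W^{1,B}_0(U)$. If $f\in L^{\widetilde B}(\Omega)$, it follows that \eqref{stokes} has a unique weak solution. It minimizes $\int_\Omega B(|Dv|)-f\cdot v$, and
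\begin{equation}\label{energy}
\int_\Omega B(|\nabla u|)\le C(n,i,s,\Omega)\int_\Omega\widetilde B(|f|).
\end{equation}
Note that $\widetilde B\lesssim\Phi$, as one sees on choosing $t=b^{-1}(\tau/2)$ in the definition of $\Phi(\tau)$.

\subsection{Traces}
Let $\gamma\in\cM_\lambda$. We write $G=\{x_n>\gamma(x')\}$, $y=x_n-\gamma(x')$, $G_R=G\cap B_R(0)$ and $\nabla'=(\partial_1,\dots,\partial_{n-1})$. The ball in $\R^{n-1}$ with center $0$ and radius $R$ is denoted by $B'_R$. The trace of $v$ on $\partial G$ is regarded as the function $\bar v(z)=v(z,\gamma(z))$.

\begin{lemma}\label{traces}
Let $\gamma(0)=0$, $R\ge1$ and $v\in W^{1,2}(G_{3R})$. Denote by $\|\cdot\|$ and $\|\cdot\|_{1,2}$ the norms in $L^2(G_{3R})$ and $W^{1,2}(G_{3R})$. Then, with constants depending on $n$ and $R$,
\begin{gather}
\int_{B'_R}|\bar v|^2\lesssim\|v\|\,\|v\|_{1,2},\qquad\int_{G_R}\frac{|v(x)-\bar v(x')|^2}{y^2}\,dx\lesssim\|\nabla v\|^2,\label{T1}\\
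[\bar v]^2_{B'_R}\lesssim\big(\|\nabla'v\|+\lambda\|\nabla v\|+\|v\|\big)\|v\|_{1,2},\label{T2}\\
\iint_{B_R'\times B_R'}\frac{|\nabla\gamma(z)-\nabla\gamma(\zeta)|^2}{|z-\zeta|^n}|\bar v(z)|^2\,dz\,d\zeta\lesssim\lambda^2\|v\|_{1,2}^2.\label{T3}
\end{gather}
\end{lemma}

\begin{proof}
The second inequality in \eqref{T1} is Hardy's inequality on vertical segments. For the others, let $w(z,y)=\theta(z,y)v(z,y+\gamma(z))$ for $y>0$. Here $\theta$ is a smooth cut-off function, supported in $B'_{2R}\times(-R,R)$ and equal to $1$ on $B'_R\times\{0\}$. The Fourier transform in $z$ satisfies
\[
|\hat w(\xi,0)|^2\le2\int_0^\infty|\hat w|\,|\partial_y\hat w|\,dy .
\]
Integrating in $\xi$ gives the first inequality in \eqref{T1}. Multiplying by $|\xi|$ first gives $[w(\cdot,0)]^2_{\R^{n-1}}\lesssim\|\nabla_zw\|_{L^2}\|\partial_yw\|_{L^2}$, which implies \eqref{T2}. Finally, \eqref{T3} is \eqref{mult} applied to $w(\cdot,0)$.
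\end{proof}

The class $\cM_\lambda$ is invariant under translations, and under the dilations $\gamma\mapsto\gamma(r\,\cdot)/r$ with $r\le1$. By Jensen's inequality and translation invariance, it is also preserved by mollification.

\section{Second-order regularity: local estimates}\label{local}

We call $a$ \emph{regular} if, besides \eqref{indices}, it belongs to $C^1([0,\infty))$ and is bounded from above and below by positive constants. Then $\bS$ and $\bV$ are bi-Lipschitz maps of class $C^1$. In this section $a$ is regular, but no estimate depends on its upper and lower bounds.

Let $\gamma\in\cM_\lambda$, and let $\mathcal O$ be a ball. We consider a field $u\in W^{2,2}(G\cap\mathcal O)$ that vanishes on $\partial G\cap\mathcal O$ and solves the first two equations of \eqref{stokes} weakly in $G\cap\mathcal O$. The datum is $f=f_1+f_2$, with $f_1\in L^2$ and $f_2\in W^{1,2}$. We assume that an integrable function $F$ satisfies
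\begin{equation}\label{F}
|f_1|^2\le a(t)\big(F+2a(t)t^2\big)\quad\text{for all }t\ge0,\qquad\widetilde B(|\nabla f_2|)\le F .
\end{equation}
Write $D=Du$, $S=\bS(D)$ and $V=\bV(D)$. These functions belong to $W^{1,2}$. By \eqref{equiv} and the identity $\partial_j\partial_ku_l=\partial_jD_{lk}+\partial_kD_{lj}-\partial_lD_{jk}$, for each $k$,
\begin{equation}\label{chain}
\partial_kS:\partial_kD\approx|\partial_kV|^2,\qquad\sqrt{a(|D|)}\,|\nabla^2u|\lesssim|\nabla V|,\qquad|\nabla S|\lesssim\sqrt{a(|D|)}\,|\nabla V| .
\end{equation}

The pressure is eliminated as follows. Fix $k\in\{1,\dots,n\}$. For a matrix $P$, set
\[
\cT(\nabla S,P)=\partial_kS:P-(\dv S)_k\operatorname{tr}P .
\]
This is a bilinear form with constant coefficients. If $\phi\in C_0^\infty(G\cap\mathcal O)$, the field $e_k\dv\phi-\partial_k\phi$ is divergence-free. Using it as a test function yields
\begin{equation}\label{identity}
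\int\cT(\nabla S,\nabla\phi)=\int f\cdot(e_k\dv\phi-\partial_k\phi).
\end{equation}
By density, \eqref{identity} holds for every $\phi\in W^{1,2}_0(G\cap\mathcal O)$, divergence-free or not. Since $\dv\partial_ku=0$, we also have
\begin{equation}\label{coercive}
\cT(\nabla S,\nabla\partial_ku)=\partial_kS:\partial_kD\approx|\partial_kV|^2 .
\end{equation}

The next lemma is the core of the paper. In it, $\nu=\nu(z)$ is the outer unit normal to $\partial G$.

\begin{lemma}\label{key}
There exists $\Lambda=\Lambda(n)\ge6$ with the following property. Let $\gamma(0)=0$, $R\ge1$ and $\mathcal O=B_{\Lambda R}(0)$. Set $E=B'_{\Lambda R/3}$ and
\[
\cY_k=\|\nu_k\|^2_{L^\infty}[\bar V]_E^2+\iint_{E\times E}\frac{|\nabla\gamma(z)-\nabla\gamma(\zeta)|^2}{|z-\zeta|^n}|\bar V(z)|^2\,dz\,d\zeta .
\]
Then, for $k=1,\dots,n$ and $\ep>0$,
\begin{equation}\label{keyest}
\int_{G_R}|\partial_kV|^2\le\ep\int_{G_{\Lambda R}}|\nabla V|^2+C\,\cY_k+C\int_{G_{\Lambda R}}B(|\nabla u|)+F,
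\end{equation}
where $C=C(n,i,s,R,\ep)$.
\end{lemma}

\begin{proof}
The constants in $\lesssim$ may depend on $n,i,s,R$. Norms are taken over $G_{\Lambda R}$.

\emph{Step 1. Boundary values.} The tangential derivatives of $u$ vanish on $\partial G$, so the trace of $\nabla u$ has the form $\omega\otimes\nu$. As $\dv u=0$, we have $\omega\cdot\nu=0$, whence $\omega=2\bar D\nu$. The trace $g$ of $\partial_ku$ is therefore
\[
g(z)=L(z)\bar D(z),\qquad\text{where }L(z)P=2\nu_k(z)\,P\nu(z).
\]
Note that $|L(z)|\le2|\nu_k(z)|$ and $|L(z)-L(\zeta)|\lesssim|\nabla\gamma(z)-\nabla\gamma(\zeta)|$. Also, $\bar V=\bV(\bar D)$.

\emph{Step 2. The extension.} Let $\{Q_j\}$ be a Whitney decomposition of $G$ into dyadic cubes with sides $\ell_j$ \cite[Chapter VI]{Stein}. Let $\{\chi_j\}$ be an associated partition of unity, with $\chi_j\in C_0^\infty(Q_j^*)$, $Q_j^*=\frac98Q_j$ and $|\nabla^h\chi_j|\lesssim\ell_j^{-h}$. On $Q_j^*$ we have $y\approx\ell_j$. Let $I_j$ be the projection onto $\R^{n-1}$ of $c_0Q_j$. The dimensional constant $c_0$ is chosen so that $c_0Q_j$ contains every $Q_h^*$ that meets $Q_j^*$.

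Below, $j$ ranges over the indices such that $Q^*_j$ meets $B_{2R}(0)$. Then $\ell_j\lesssim1$. We fix $\Lambda$ so that $Q_j^*\subset G_{\Lambda R/3}$ and $I_j\subset E$ for all such $j$. On the union of these $Q_j^*$ define
\[
W=\sum_h\chi_h\,g_h,
\]
where $g_h$ is the mean of $g$ over the projection of $Q_h$.

Denote by $\av{\cdot}$ the mean with respect to $(x,\xi,z,\zeta)\in Q_j^*\times Q_j^*\times I_j\times I_j$. Since $\sum\chi_h=1$, on $Q_j^*$ we have
\begin{equation}\label{W}
|W-c|\lesssim\av{|g(z)-c|}\quad(c\in\R^n),\qquad\ell_j|\nabla W|+\ell_j^2|\nabla^2W|\lesssim\av{|g(z)-g(\zeta)|}.
\end{equation}
A given point $z$ lies in $I_j$ for boundedly many cubes of each size. If $z,\zeta\in I_j$, then $\ell_j\gtrsim|z-\zeta|$. Summing geometric series, we obtain for nonnegative functions $H$
\begin{equation}\label{sums}
\sum_j\ell_j^n\av{H(z)}\lesssim\int_EH,\qquad\sum_j\ell_j^{n-2}\av{H(z,\zeta)}\lesssim\iint_{E\times E}\frac{H(z,\zeta)}{|z-\zeta|^n}\,dz\,d\zeta .
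\end{equation}
By \eqref{W}, \eqref{sums} and \eqref{T2}, both $\nabla W$ and $(W(x)-g(x'))/y$ belong to $L^2(G_{2R})$. By \eqref{T1}, so does $(\partial_ku(x)-g(x'))/y$. Hence
\[
Z:=\partial_ku-W
\]
belongs to $W^{1,2}(G_{2R})$ and has zero trace on $\partial G$.

Let $\Delta$ and $Y$ be the quantities in Theorem \ref{four} with
\[
P=D(x),\quad P'=D(\xi),\quad Q=\bar D(z),\quad Q'=\bar D(\zeta),\quad L=L(z),\quad L'=L(\zeta).
\]
Thus $LQ-L'Q'=g(z)-g(\zeta)$. Step 1 and \eqref{sums} yield
\begin{equation}\label{sumY}
\sum_j\ell_j^{n-2}\av{Y^2}\lesssim\cY_k .
\end{equation}
Next, $\av{\Delta^2}\lesssim\av{|V(x)-\bar V(x')|^2}+\av{|\bar V(z)-\bar V(\zeta)|^2}$. Apply \eqref{T1} to the first term, and \eqref{sums} and \eqref{T2} to the second. This shows that, for every constant matrix $V_0$,
\begin{equation}\label{sumD}
\sum_j\ell_j^{n-2}\av{\Delta^2}\lesssim\|V-V_0\|_{1,2}^2 .
\end{equation}

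\emph{Step 3. The main term.} Take $\eta\in C_0^\infty(B_{2R}(0))$ with $0\le\eta\le1$ and $\eta=1$ on $B_R(0)$. Insert $\phi=\eta Z$ in \eqref{identity}. By \eqref{coercive},
\[
\int_{G_R}|\partial_kV|^2\lesssim|J_1|+|J_2|+|J_3|,
\]
where
\[
J_1=\int\eta\,\cT(\nabla S,\nabla W),\qquad J_2=\int\cT(\nabla S,Z\otimes\nabla\eta),\qquad J_3=\int f\cdot(e_k\dv\phi-\partial_k\phi).
\]
Write $J_1=\sum_j\int\cT(\nabla S,\chi_j\eta\nabla W)$. In the $j$-th term, replace $S$ by $S-(S)_{Q_j^*}$ and integrate by parts. No boundary integral appears, and \eqref{W} gives
\[
|J_1|\lesssim\sum_j\ell_j^{n-2}\,\av{|S(x)-S(\xi)|\,|g(z)-g(\zeta)|}.
\]
Now apply the four-point inequality \eqref{fourpoint}, followed by \eqref{sumY} and \eqref{sumD}. For every $\ep>0$ and every constant $V_0$, we obtain
\begin{equation}\label{core}
\int_{G_R}|\partial_kV|^2\le\ep\|V-V_0\|^2_{1,2}+C_\ep\cY_k+C\big(|J_2|+|J_3|\big).
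\end{equation}
The condition \eqref{mult} has not been used so far.

\emph{Step 4. Lower-order terms.} Take $V_0=0$. Integrate by parts in $J_2$, and in the part of $J_3$ that contains $f_2$. Since $Z$ vanishes on $\partial G$,
\begin{equation}\label{J23}
|J_2|+|J_3|\lesssim\int_{G_{2R}}(|S|+|f_1|)\big(|\nabla^2u|+|\nabla W|\big)+\big(|S|+|f_1|+|\nabla f_2|\big)\big(|\nabla u|+|W|\big).
\end{equation}
Set $\cL^2=\int_{G_{\Lambda R}}B(|\nabla u|)+F$, so that $\|V\|\lesssim\cL$.

By \eqref{chain}, and \eqref{F} with $t=|D|$, we have $(|S|+|f_1|)|\nabla^2u|\lesssim(|V|+F^{1/2})|\nabla V|$.

By \eqref{crude1}, by \eqref{two}, and by \eqref{F} with $t=|\bar D(z)|+|\bar D(\zeta)|$,
\[
(|S(x)|+|f_1(x)|)\,|g(z)-g(\zeta)|\lesssim\big(|V(x)|+F(x)^{1/2}+|\bar V(z)|+|\bar V(\zeta)|\big)(Y+\Delta).
\]
Use \eqref{W}, the Cauchy--Schwarz inequality, and \eqref{sums}--\eqref{sumD}. As $\cY_k\lesssim\|V\|_{1,2}^2$ by Lemma \ref{traces}, we get
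\[
\int_{G_{2R}}(|S|+|f_1|)|\nabla W|\lesssim\big(\cL+\|\bar V\|_{L^2(E)}\big)\|V\|_{1,2}.
\]

Finally, \eqref{F} and Young's inequality imply that $(|S|+|f_1|+|\nabla f_2|)\,t\lesssim|V|^2+F+B(t)$ for all $t\ge0$. By \eqref{W}, Jensen's inequality and \eqref{sums}, $\int_{G_{2R}}B(|W|)\lesssim\|\bar V\|^2_{L^2(E)}$.

Since $\|\bar V\|^2_{L^2(E)}\lesssim\cL\|V\|_{1,2}$ by \eqref{T1}, the right-hand side of \eqref{J23} is at most $\ep\|\nabla V\|^2+C_\ep\cL^2$. Together with \eqref{core}, this proves \eqref{keyest}.
\end{proof}

\begin{proposition}\label{localest}
There exist structural constants $\lambda$ and $C$ such that, if $\gamma\in\cM_\lambda$ and $\mathcal O=B_\rho$ is any ball of radius $\rho\le1$, then
\begin{equation}\label{locest}
\int_{G\cap B_{\rho/2}}|\nabla V|^2\le C\int_{G\cap B_\rho}\rho^{-2}B(|\nabla u|)+F .
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $\gamma(0)=0$ and that $u$ is defined in $G_{\Lambda^2}$. Set
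\[
\cN^2=\int_{G_{\Lambda^2}}|\nabla V|^2,\qquad\cL^2=\int_{G_{\Lambda^2}}B(|\nabla u|)+F .
\]
If $k<n$, then $|\nu_k|\le\lambda$. Lemma \ref{key} with $R=\Lambda$, together with \eqref{T2} and \eqref{T3}, gives for every $\ep_2>0$
\begin{equation}\label{tang}
\|\nabla'V\|^2_{L^2(G_\Lambda)}\le(\ep_2+C_{\ep_2}\lambda^2)\cN^2+C_{\ep_2}\cL^2 .
\end{equation}
For $k=n$ we use Lemma \ref{key} with $R=1$, and the product structure of \eqref{T2}. For every $\ep_1>0$,
\begin{equation}\label{norm}
\|\partial_nV\|^2_{L^2(G_1)}\le\ep_1\cN^2+C_{\ep_1}\big(\|\nabla'V\|_{L^2(G_\Lambda)}+\lambda\cN+\cL\big)(\cN+\cL).
\end{equation}
Given $\ep>0$, choose first $\ep_1$, then $\ep_2$, and then $\lambda$ small enough. We conclude that
\begin{equation}\label{unit}
\int_{G_1}|\nabla V|^2\le\ep\cN^2+C_\ep\cL^2 .
\end{equation}
If instead $B_2(0)\subset G$, the same bound holds with $G_{\Lambda^2}$ replaced by $B_2(0)$. To see this, test \eqref{identity} with $\eta\,\partial_ku$, and argue as in Step 4 above with $W=0$.

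Let $r\le1$. The field $u(r\,\cdot)/r$ solves the system with datum $rf(r\,\cdot)$, and this datum satisfies \eqref{F} with $r^2F(r\,\cdot)$ in place of $F$. So the two bounds can be rescaled. For any $x$, the ball $B_{2r}(x)$ is contained in $G$, or is disjoint from $G$, or meets $\partial G$. In the last case $B_r(x)\subset B_{3r}(x_0)$ for some $x_0\in\partial G\cap B_{2r}(x)$.

Let $\Lambda_1=3\Lambda^2+2$, let $h=|\nabla V|\chi_G$, and let $A$ be $\rho^2$ times the integral on the right-hand side of \eqref{locest}. We have shown that
\[
r^2\int_{B_r(x)}h^2\le\ep r^2\int_{B_{\Lambda_1r}(x)}h^2+C_\ep A\qquad\text{whenever }B_{\Lambda_1r}(x)\subset B_\rho .
\]
Let $M$ be the supremum of the left-hand side over all balls with $B_{2\Lambda_1r}(x)\subset B_\rho$. It is finite, because $V\in W^{1,2}$. Cover $B_{\Lambda_1r}(x)$ by $N=N(n)$ balls of radius $r/2$ centered in it. This yields $M\le4N\ep M+C_\ep A$. The choice $\ep=1/(8N)$ fixes $\lambda$ and gives $M\le CA$. Inequality \eqref{locest} follows by one more covering.
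\end{proof}

\section{Second-order regularity: Dirichlet problems}\label{global}

From now on, $\lambda$ is the constant of Proposition \ref{localest}. We first remove the a priori assumption $u\in W^{2,2}$ when $a$ is regular.

For smooth boundaries this is classical; see \cite{GM,MNR}. Namely, let $a$ be regular, $\gamma\in C^\infty$ and $f\in L^2$. Then a weak solution in $W^{1,2}(G\cap B_\rho)$ that vanishes on $\partial G\cap B_\rho$ belongs to $W^{2,2}(G\cap B_{\rho/2})$. We recall the reason. Difference quotients give interior regularity, and show that the derivatives of $\nabla u$ and $\pi$ along $\partial_k+\partial_k\gamma\,\partial_n$, $k<n$, are in $L^2$ up to the boundary. With $N=(-\nabla\gamma,1)$ and $w=\partial_n^2u$, the equations then show that $w\cdot N$ and $\bS'(Du)[(w\otimes N)_{\rm sym}]N-\partial_n\pi\,N$ are in $L^2$. Multiplying the latter by the component of $w$ orthogonal to $N$ removes the pressure, and uniform ellipticity gives $w\in L^2$.

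\begin{lemma}\label{qualitative}
Let $a$ be regular, $\partial\Omega\in\cM_\lambda$ and $f\in L^2(\Omega)$. Then the weak solution to \eqref{stokes} belongs to $W^{2,2}(\Omega)$.
\end{lemma}

\begin{proof}
We only need to consider a ball $B_\rho$, $\rho\le1$, such that $\Omega\cap B_\rho=G\cap B_\rho$. Extend $u$ and $f$ by zero outside $\Omega$. Mollifying $\gamma$ and subtracting constants, we find smooth functions $\gamma_m\in\cM_\lambda$ with $\gamma_m\le\gamma$ and $\gamma_m\to\gamma$ uniformly. Let $G^m\supset G$ be their epigraphs.

Let $u_m$ minimize $J(v)=\int_{B_\rho}B(|Dv|)-f\cdot v$ among the divergence-free fields $v\in u+W_0^{1,2}(B_\rho)$ that vanish outside $G^m$. Since $J(u_m)\le J(u)$, Korn's inequality shows that $\{u_m\}$ is bounded in $W^{1,2}(B_\rho)$. Any weak limit $\tilde u$ vanishes outside $G$ and satisfies $J(\tilde u)\le J(u)$. Moreover $\tilde u-u$, extended by zero, belongs to $W^{1,2}_0(\Omega)$. By uniqueness of the minimizer in $\Omega$, $\tilde u=u$.

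By the classical result, $u_m\in W^{2,2}(G^m\cap B_{\rho/2})$. Apply Proposition \ref{localest} with $f_1=f$ and $F=|f|^2/\inf a$, and use \eqref{chain}. This bounds $\nabla^2u_m$ in $L^2(G\cap B_{\rho/4})$ uniformly in $m$. Hence $u\in W^{2,2}(G\cap B_{\rho/4})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1. Regularization.} For $\delta\in(0,1)$, define
\[
a_\delta(t)=a(\vartheta_\delta(t)),\qquad\vartheta_\delta(t)=\sqrt{\frac{\delta^2+t^2}{1+\delta^2t^2}} .
\]
One has $\delta\le\vartheta_\delta\le1/\delta$ and $0\le t\vartheta_\delta'/\vartheta_\delta\le1$. So $a_\delta$ is regular, its indices lie in $[i,s]$, and $a_\delta(1)=a(1)$. Objects built from $a_\delta$ carry the subscript $\delta$. As $\delta\to0$, the maps $\bS_\delta$, $\bV_\delta^{-1}$ and $\widetilde B_\delta$ converge locally uniformly to $\bS$, $\bV^{-1}$ and $\widetilde B$.

The quantity $a(\vartheta_\delta(t))\vartheta_\delta(t)^2$ is at most $2a_\delta(t)t^2$ if $t\ge\delta$, and at most $CB(\delta)$ if $t<\delta$. By the definition of $\Phi$,
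\begin{equation}\label{Phidelta}
\tau^2\le a_\delta(t)\big(\Phi(\tau)+CB(\delta)+2a_\delta(t)t^2\big)\qquad\text{for all }t,\tau\ge0 .
\end{equation}
Choosing $t=b_\delta^{-1}(\tau/2)$ here shows that $\widetilde B_\delta(\tau)\lesssim\Phi(\tau)+B(\delta)$.

\emph{Step 2. Uniform bounds.} Let $f_1^m=f_1\chi_{\{|f_1|\le m\}}$, and let $f_2^m\in C^\infty(\overline\Omega)$ converge to $f_2$ in $W^{1,\widetilde B}(\Omega)$. Choose $\delta_m\to0$ so fast that replacing $\widetilde B$ by $\widetilde B_{\delta_m}$ changes $\int_\Omega\widetilde B(|f_2^m|)+\widetilde B(|\nabla f_2^m|)$ by at most $1/m$.

Let $u_m$ solve \eqref{stokes} with viscosity $a_{\delta_m}$ and datum $f_1^m+f_2^m$, and set $V_m=\bV_{\delta_m}(Du_m)$. By Lemma \ref{qualitative}, $u_m\in W^{2,2}(\Omega)$. By \eqref{Phidelta}, condition \eqref{F} holds with
\[
F=\Phi(|f_1|)+CB(\delta_m)+\widetilde B_{\delta_m}(|\nabla f_2^m|).
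\]
Cover $\overline\Omega$ by finitely many balls $B_{\rho/2}$ such that $B_\rho$ lies in $\Omega$ or in a boundary chart. Proposition \ref{localest} and \eqref{energy} yield
\begin{equation}\label{uniform}
\limsup_{m\to\infty}\int_\Omega B_{\delta_m}(|\nabla u_m|)+|\nabla V_m|^2\le C\int_\Omega\Phi(|f_1|)+\widetilde B(|f_2|)+\widetilde B(|\nabla f_2|).
\end{equation}

\emph{Step 3. The limit.} By \eqref{growth}, with constants independent of $\delta$,
\[
t^{2+i}+b_\delta(t)^{\frac{2+s}{1+s}}\le C(1+B_\delta(t)).
\]
So, along a subsequence, $u_m\rightharpoonup\tilde u$ in $W_0^{1,2+i}(\Omega)$, and $V_m\to\tilde V$ weakly in $W^{1,2}(\Omega)$ and almost everywhere. Then $Du_m\to\bV^{-1}(\tilde V)$ almost everywhere, whence $\tilde V=\bV(D\tilde u)$.

The stresses $\bS_{\delta_m}(Du_m)$ are bounded in $L^{\frac{2+s}{1+s}}(\Omega)$ and converge almost everywhere to $\bS(D\tilde u)$. Hence $\tilde u$ satisfies the weak formulation of \eqref{stokes}. Since $D\tilde u\in L^B(\Omega)$, inequality \eqref{korn1}, applied to mollifications of the zero extension of $\tilde u$, shows that $\tilde u\in W^{1,B}_0(\Omega)$. By uniqueness, $\tilde u=u$. Estimate \eqref{mainest} follows from \eqref{uniform} by lower semicontinuity.
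\end{proof}

\begin{remark}
The proof also applies without the pressure and the constraint. One tests with $-\partial_k\phi$, so that $\cT(\nabla S,P)=\partial_kS:P$, and one takes $L(z)P=\nu_k(2P\nu-(P\nu\cdot\nu)\nu)$. Thus the regularity of \cite{BR22,BD} holds for $\partial\Omega\in\cM_\lambda$ and data as in Theorem \ref{main}. The same is true with $\nabla u$ in place of $Du$, with $L(z)P=\nu_kP\nu$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{power}]
If $a$ is non-increasing, then $\Phi\lesssim\widetilde B$. Indeed, the expression defining $\Phi(\tau)$ is negative for $t>b^{-1}(\tau)$, and at most $\tau b^{-1}(\tau)$ otherwise. If $\inf a>0$, then $\Phi(\tau)\le\tau^2/\inf a$. So Theorem \ref{main} applies with $f=f_1$ in cases (i) and (ii), and with $f=f_2$ in case (iii).

Let $n=3$. The Sobolev and Korn inequalities give $\nabla u\in L^{3p}(\Omega)$. By the chain rule,
\begin{align*}
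|\nabla^2u|&\lesssim(\kappa+|Du|)^{\frac{2-p}2}|\nabla\bV(Du)|&&\text{if }p\le2,\\
|\nabla\bS(Du)|&\lesssim(\kappa+|Du|)^{\frac{p-2}2}|\nabla\bV(Du)|&&\text{if }p>2 .
\end{align*}
The remaining assertions follow from H\"older's inequality and the equation $\nabla\pi=f+\dv\bS(Du)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{NS}]
Here $W^{1,B}\subset W^{1,2}$. Take divergence-free fields $u_m\in C_0^\infty(\Omega)$ that converge to $u$ in $W^{1,2}(\Omega)$. Let $v_m$ solve \eqref{stokes} with $(u_m\cdot\nabla)v_m$ added on the left-hand side. It exists because the operator is monotone and coercive. Subtract the two systems and test with $v_m-u$. This gives
\[
\|\nabla(v_m-u)\|_{L^2}^2\le C\Big|\int_\Omega((u_m-u)\cdot\nabla)u\cdot(v_m-u)\Big|,
\]
so $v_m\to u$ in $W^{1,2}(\Omega)$.

Apply Theorem \ref{main} with $f_1=f-(u_m\cdot\nabla)v_m\in L^2(\Omega)$. We get $V_m=\bV(Dv_m)\in W^{1,2}(\Omega)$, and $\|\nabla v_m\|_{W^{1,2}}\le C\|V_m\|_{W^{1,2}}$ because $\bV^{-1}$ is Lipschitz. Moreover,
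\[
\|V_m\|^2_{W^{1,2}}\le C\big(\|f\|_{L^2}^2+\|u_m\|_{L^6}^2\|\nabla v_m\|_{L^3}^2\big)\le C\big(\|f\|_{L^2}^2+\|\nabla u_m\|_{L^2}^2\|\nabla v_m\|_{L^2}\|V_m\|_{W^{1,2}}\big).
\]
Absorbing the last factor and letting $m\to\infty$ proves \eqref{NSest}. For the unsteady problem, apply \eqref{NSest} at almost every time, with datum $f-\partial_tu$.
\end{proof}

\section{H\"older continuity in the plane}

We refine Step 4 in the proof of Lemma \ref{key} to obtain a reverse H\"older inequality. In the interior, the argument is along the lines of \cite{DK}.

\begin{proof}[Proof of Theorem \ref{plane}]
The functions $a_\delta$ are monotone. By Section \ref{global}, it suffices to bound $V$ in $W^{1,q}(\Omega)$ for the regularized problems with datum $f$, uniformly in $\delta$. The H\"older continuity of $Du$ then follows from Morrey's embedding, since $\bV^{-1}$ is locally H\"older continuous. We drop the subscript $\delta$. Constants may depend on $i,s,a(1),\Omega$ and $\|f\|_{W^{1,\infty}}$.

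By \eqref{uniform}, $V$ is bounded in $W^{1,2}(\Omega)$. By the Sobolev embedding and \eqref{korn1} for powers of $B$, the function $B(|\nabla u|)$ is bounded in every $L^\sigma(\Omega)$, $\sigma<\infty$. Since $\alpha>\frac12$,
\[
\Psi=\operatorname{dist}(\cdot,\partial\Omega)^{2\alpha-2}\big(1+B(|\nabla u|)\big)\chi_\Omega
\]
is bounded in $L^\sigma$ for some $\sigma>1$.

\emph{Step 1. Normalization.} Take tangent coordinates at a boundary point, and rescale by a small factor $r$. Then
\[
\gamma(0)=\gamma'(0)=0,\qquad|\gamma'(z)-\gamma'(\zeta)|\lesssim r^\alpha|z-\zeta|^\alpha,\qquad|\nabla f|\lesssim r^2
\]
in $B_{\Lambda^2}(0)$. We extend $\gamma$ outside with Lipschitz constant $Cr^\alpha$. Then \eqref{T1}, \eqref{T2} and \eqref{core} are available with $\lambda=Cr^\alpha$.

Let $V_0$ be the orthogonal projection of $(\bar V)_{B_1'}$ onto the line spanned by $(e_1\otimes e_2)_{\rm sym}$. Let $D_0=\bV^{-1}(V_0)$, and let $P_0$ be the multiple of $e_1\otimes e_2$ whose symmetric part is $D_0$. Set
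\[
\cN^2=\int_{G_{\Lambda^2}}|\nabla V|^2,\qquad\cL^2=\int_{G_{\Lambda^2}}|V-V_0|^2+r^{2\alpha}\big(1+B(|\nabla u|)\big).
\]
Let $R\in\{1,\Lambda\}$, and adopt the notation of Lemma \ref{key}. By \eqref{T1},
\[
\mathcal E:=\cL^2+\int_E|\bar V-V_0|^2+r^{2\alpha}\int_E|\bar V|^2\lesssim\cL^2+\cL\,\cN .
\]
Because $\alpha>\frac12$, the double integral in $\cY_k$ is $\lesssim r^{2\alpha}\int_E|\bar V|^2\le\mathcal E$. Also $r^{2\alpha}|V_0|^2\lesssim\mathcal E$.

\emph{Step 2. An estimate for $Z$.} Put $t_0=|D_0|$ and $\varphi(\tau)=a(t_0+\tau)\tau^2$. The indices of $a(t_0+\cdot)$ lie in $[i,s]$. So $\varphi$ is equivalent to a Young function for which \eqref{korn2} holds, uniformly in $t_0$. By \eqref{equiv}, $\varphi(|P-D_0|)\approx|\bV(P)-V_0|^2$. We claim that
\begin{equation}\label{Z}
\int_{G_{2R}}\varphi(|Z|)\lesssim\mathcal E .
\end{equation}

Since $P_0e_k=L(0)D_0$, we have $|g-P_0e_k|\lesssim|\bar D-D_0|+r^\alpha t_0$. Hence $\varphi(|g-P_0e_k|)\lesssim|\bar V-V_0|^2+r^{2\alpha}|V_0|^2$. By \eqref{W}, \eqref{sums} and Jensen's inequality, $\int_{G_{2R}}\varphi(|W-P_0e_k|)\lesssim\mathcal E$.

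To treat $\nabla u-P_0$, fix $\theta\in C_0^\infty(B_{1/4}(e_2/2))$ with integral $1$, and let $\Theta(x)=\int_{x_2}^\infty\partial_1\theta(x_1,t)\,dt$. As $u=0$ on $\partial G$ and $(P_0)_{21}=(D_0)_{22}=0$, two integrations by parts give
\[
\int\theta\,(\nabla u-P_0)_{21}=\int\theta\,\partial_1u_2=-\int_G\Theta\,(D-D_0)_{22}.
\]
A $2\times2$ matrix is determined by its symmetric part and one off-diagonal entry. Therefore, with $U=G_{2R}$,
\[
|(\nabla u)_U-P_0|\lesssim\int_U|D-D_0|+|\nabla u-(\nabla u)_U| .
\]
The sets $U$ are uniformly star-shaped with respect to a ball. So \eqref{korn2} and Jensen's inequality yield $\int_U\varphi(|\nabla u-P_0|)\lesssim\int_U|V-V_0|^2$. This proves \eqref{Z}.

\emph{Step 3. The terms $J_2$ and $J_3$.} Integrating by parts,
\[
|J_3|\lesssim r^2\int_{G_{2R}}|\nabla u|+|W|\lesssim\mathcal E .
\]
Suppose that $a$ is non-decreasing. Then $a(|D|)|Z|^2\le\varphi(|D-D_0|)+\varphi(|Z|)$. By \eqref{chain} and \eqref{Z}, $|J_2|\lesssim\cN\mathcal E^{1/2}$.

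Suppose that $a$ is non-increasing. Set $S_0=\bS(D_0)$ and integrate by parts, to get
\[
|J_2|\lesssim\int_{G_{2R}}|S-S_0|\big(|\nabla^2u|+|Z|+|\nabla W|\big).
\]
By \eqref{equiv} and \eqref{chain},
\[
|S-S_0||\nabla^2u|\lesssim|V-V_0||\nabla V|,\qquad|S-S_0||Z|\lesssim|V-V_0|^2+\varphi(|Z|).
\]
For the term with $\nabla W$, use \eqref{crude2} with $P'=D_0$, and then \eqref{W}--\eqref{sumY}. This bounds its integral by $C(\mathcal E\,\cY_k)^{1/2}$.

In both cases, \eqref{core} becomes
\[
\int_{G_R}|\partial_kV|^2\le\ep\cN^2+C_\ep\|\nu_k\|_{L^\infty}^2[\bar V]_E^2+C_\ep\cL^2 .
\]
Apply \eqref{T2} to $V-V_0$. We obtain \eqref{tang} and \eqref{norm} with the present $\cL$ and $\lambda=Cr^\alpha$. Hence \eqref{unit} holds for every $\ep>0$, provided that $r\le r_0(\ep)$.

\emph{Step 4. Conclusion.} On $\partial G$, the matrix $\bar V$ is a multiple of $(\nu^\perp\otimes\nu)_{\rm sym}$. Thus $|V_0-(\bar V)_{B_1'}|\lesssim r^\alpha\int_{B_1'}|\bar V|$. By the Sobolev--Poincar\'e and trace inequalities in $W^{1,1}$,
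\[
\int_{G_{\Lambda^2}}|V-V_0|^2\lesssim\Big(\int_{G_{\Lambda^2}}|\nabla V|\Big)^2+r^{2\alpha}\int_{G_{\Lambda^2}}|V|^2 .
\]
For interior balls, the same argument applies with $V_0$ the mean of $V$, with $P_0$ the sum of $D_0$ and the mean of the skew part of $\nabla u$, and with $W=P_0e_k$. In this case $J_1=0$, and \eqref{Z} is just \eqref{korn2}.

Now scale back, and let $h=|\nabla V|\chi_\Omega$. For every $\ep>0$ and all balls in $\R^2$ of radius $r\le r_0(\ep)$,
\[
\fint_{B_r}h^2\le\ep\fint_{B_{\Lambda_1r}}h^2+C_\ep\Big(\fint_{B_{\Lambda_1r}}h\Big)^2+C_\ep\fint_{B_{\Lambda_1r}}\Psi .
\]
By covering, $\Lambda_1$ can be replaced by $2$, at the cost of a fixed factor. Take $\ep$ small. Gehring's lemma, in the form due to Giaquinta and Modica \cite[Chapter V, Proposition 1.1]{Gia}, then bounds $h$ in $L^q$ for some $q>2$. Both $q$ and the bound are independent of $\delta$.
\end{proof}

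\end{document}
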